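\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\dG}{\check G}
\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\LG}{{}^LG}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\pH}{{}^p\!H}
\newcommand{\ad}{\on{ad}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Hk}{\on{Hk}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\soc}{\on{soc}}
\newcommand{\id}{\on{id}}

\begin{document}
\title{Rigid automorphic data and rigid local systems}
\author{Claude}
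\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D24, 22E57, 11F70}

\begin{abstract}
Let $G$ be a quasi-split semisimple group over the function field of a curve. Z.~Yun introduced weakly rigid automorphic data for $G$ and predicted that they give rise to cohomologically rigid local systems. We prove this prediction, for $\ell$-adic sheaves in every positive characteristic and for $D$-modules, with arbitrary ramification. We show that every such datum has Hecke eigensheaves, and that all their eigenvalues are irreducible and cohomologically rigid. For a datum which is not rigid, we bound the adjoint cohomology of an eigenvalue by the self-extensions of the eigensheaf.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The goal}
Let $X$ be a smooth projective curve and $j:U\hookrightarrow X$ the complement of a finite set $S$. A local system $\sigma$ on $U$ with semisimple structure group $\dG$ is \emph{cohomologically rigid} if
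\[H^*(X,j_{!*}\ad\sigma)=0.\]
Frenkel and Gross \cite{FG} found an irregular connection with this property for every simple group. Chen \cite{C} established it for the $\theta$-connections attached to stable gradings with Kac coordinate $s_0=1$. Both proofs are computations with the connection matrix.

The main general source of candidates is automorphic \cite{HNY,Y1}. An \emph{automorphic datum} for the dual group $G$ prescribes a level subgroup and a character at each point of $S$. We call it \emph{rigid} if only finitely many bundles with level structure can support a sheaf transforming under these characters. This is the geometric form of Yun's weak rigidity \cite[\S2.7]{Y1}. The expectation behind the method \cite[\S1.1, \S1.3]{Y1} is that the Langlands parameters of such a datum are cohomologically rigid.

We prove that this is always so. For every rigid datum we establish the following.
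\begin{enumerate}
\item The Hecke functors are exact, and every simple automorphic sheaf is a direct summand of a semisimple Hecke eigensheaf.
\item The eigenvalue $\sigma$ of any Hecke eigensheaf is irreducible.
\item We have $H^*(X,j_{!*}\ad\sigma)=0$.
\end{enumerate}
There is no hypothesis on the characteristic, the depth or the shape of the level groups. The automorphic sheaves are not assumed to be clean, and nothing needs to be known about the local monodromy of $\sigma$. For an arbitrary datum and an eigensheaf $F$ we also prove
\[\dim H^1(X,j_{!*}\ad\sigma)\le\dim\Ext^1(F,F).\]

\subsection{}
All these statements come from the first Chern class $e$ of the determinant line bundle on the moduli stack of bundles. Apply two Hecke functors to $e:F\to F[2]$. The result has a K\"unneth component in $H^1(U,\ad\sigma)^{\otimes2}$, and we show that it is the tensor representing $H^1_c(U,\ad\sigma)\to H^1(U,\ad\sigma)$. Its rank is $\dim H^1(X,j_{!*}\ad\sigma)$. For a rigid datum, on the other hand, $e$ vanishes on each of the finitely many relevant points. This forces the tensor to be zero.

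The relative hard Lefschetz theorem for the same class gives the exactness in (1). For (2) we extend the Hecke correspondence over $S$ and integrate the class along $X$. This produces a height operator with finitely many eigenvalues. Hecke functors change it by the Casimir tensor of the centralizer of $\sigma$, which is possible only when the centralizer is finite.

\subsection{Relation with earlier work}
Rigidity of eigenvalues has been treated one family at a time. It is proved for Kloosterman sheaves in \cite{HNY}, and conditionally for epipelagic data in \cite{Y2}. Zhu \cite{Z} and Chen--Yi \cite{CY} identify de Rham eigenvalues with the Frenkel--Gross connection and with inner $\theta$-connections. Using such identifications, Xu and Yi \cite{XY} obtain the $\ell$-adic statement for certain epipelagic data and for the Airy data of \cite{JKY}, under conditions on the characteristic. For euphotic data it is posed as an open problem in \cite[\S1.6]{JY}. Eigenvalues were constructed in \cite{Y1} under stronger rigidity assumptions, and in \cite{JY} for euphotic data.

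Proposition \ref{comm} is a form of the commutation relation in the loop-equivariant derived Satake category of Bezrukavnikov and Finkelberg \cite{BF}. We give a direct proof. Such relations were globalized by Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV} and Liu--Wang \cite{LW}. Closest to this paper, Wang \cite{W} uses them in the unramified case to identify the diagonal period of an eigensheaf with an exterior algebra. Theorem \ref{ext} is a ramified counterpart of one half of that result. The construction in \S\ref{constr} follows an idea of Drinfeld, see \cite{LZ} and compare \cite[Appendix A]{JY}. The heights in \S\ref{heights} are modelled on Beilinson's geometric height pairing \cite{B}. For unramified cusp forms, irreducibility of Arthur parameters is proved in \cite{GLR} by other means.

We do not address physical rigidity, or the converse implication from local systems to automorphic data. Yun also conjectured a formula for the adjoint conductor at each point of $S$. In general we obtain only the sum of these formulas, see \S\ref{cond}.

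\subsection{}
In \S\ref{data} we fix conventions. The commutation relation is proved in \S\ref{det}. In \S\ref{rigiddata} we study sheaves for a rigid datum and construct their eigenvalues. The main results are stated in \S\ref{main} and proved in \S\ref{proofs}. Applications to known families are in \S\ref{examples}.

\section{Automorphic data}\label{data}
\subsection{Notation}
We work in either of two settings. In the first, $k=\overline{\mathbb F}_p$ and sheaves are constructible complexes over $\Lambda=\overline{\mathbb Q}_\ell$, $\ell\ne p$, with Tate twists trivialized. In the second, $k=\Lambda=\mathbb C$ and sheaves are holonomic complexes of $D$-modules. There a local system is a vector bundle with a flat connection, possibly irregular. In both settings a local system $E$ on a curve is normalized so that $E[1]$ is perverse.

Let $X$ be a smooth connected projective curve over $k$, let $S\subset X$ be finite and nonempty, and let $U=X-S$. Let $G$ be a quasi-split semisimple group over $U$, defined by a connected Galois cover whose group $\Gamma$ acts by pinned automorphisms. Put $\LG=\dG\rtimes\Gamma$ and $\dg=\on{Lie}\dG$. We fix $u\in U$ and a point of the cover above it. An $\LG$-local system $\sigma$ is a tensor functor $V\mapsto V_\sigma$ from $\Rep\LG$ to local systems on $U$, extending the given one on $\Rep\Gamma$. We put $\ad\sigma=\dg_\sigma$ and
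\[h(\sigma)=\dim H^1(X,j_{!*}\ad\sigma)=\on{rank}\big(H^1_c(U,\ad\sigma)\to H^1(U,\ad\sigma)\big).\]
We call $\sigma$ \emph{irreducible} if it is semisimple and its centralizer $\dG_\sigma\subset\dG$ is finite. Since $U$ is affine, $H^2(U,E)=0$ for every local system $E$.

Derived categories carry their usual enhancements. So a morphism $B\to B[2]$ with a null-homotopy on an open set defines a class with supports in the complement. Suppose that $B$ is universally locally acyclic (ULA) over a smooth variety $Z$, and that $Z'\subset Z$ is a smooth divisor. By purity, the classes with supports over $Z'$ correspond to endomorphisms $\varphi$ of $B|_{Z'}$. We denote them by $[Z']\varphi$.

\subsection{Automorphic sheaves}
We follow \cite[\S2.6]{Y1}. An \emph{automorphic datum} consists, for each $x\in S$, of a connected pro-algebraic subgroup $K_x$ of finite codimension in a parahoric subgroup $P_x$, and a rank one character sheaf $\chi_x$ on a finite-dimensional quotient $K_x/K_x^+$. In the $\ell$-adic setting $\chi_x$ has finite order, as it does when it is defined over a finite field.

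Let $Y=\on{Bun}_G(K_S)$. For a variety $Z$, let $D(Z)$ be the derived category of sheaves on $\on{Bun}_G(K_S^+)\times Z$ which are equivariant under $\prod K_x/K_x^+$ against $\chi=\boxtimes\chi_x$. We regard them as twisted sheaves on $Y\times Z$, and write $D=D(\on{pt})$. The Lie algebras of the $P_x$ extend the adjoint bundle of $y\in Y$ to a vector bundle $\ad y$ on $X$.

\begin{definition}
A point $y\in Y(k)$ is \emph{relevant} if $\chi$ pulls back to the trivial sheaf on the reduced identity component $\Aut(y)^\circ$. The datum is \emph{rigid} if there are finitely many relevant points up to isomorphism.
\end{definition}
Stalks and costalks of objects of $D$ vanish at irrelevant points.

For perverse $B,B'\in D$ and sheaves $E,E'$ on $Z$ we have
\begin{equation}\label{kunneth}
\Hom^m(B\boxtimes E,B'\boxtimes E')=\bigoplus_{n\ge0}\Ext^n(B,B')\otimes\Hom^{m-n}(E,E'),
\end{equation}
where $\Ext$ is taken in $D$. We call $n$ the \emph{$Y$-degree}. It is additive under composition.

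\subsection{Hecke functors}
Let $\Hk$ classify $x\in U$ and $y_0,y_1\in Y$ with an isomorphism away from $x$. Write $p_0,p_1:\Hk\to Y$ for the projections. Geometric Satake \cite{MV} attaches to $V\in\Rep\LG$ a sheaf $\cS_V$ on $\Hk$, perverse along the affine Grassmannians. It defines
\[H_V:D(Z)\to D(Z\times U),\qquad H_V(B)=(p_0,x)_*(p_1^*B\otimes\cS_V).\]
The map $(p_0,x)$ is projective on the support. Smooth locally, $(p_1,x)$ is a product with fibre the affine Grassmannian. Hence $H_V(B)$ is ULA over $U$ for $B\in D$. Fusion gives
\begin{equation}\label{fusion}
H_VH_W\simeq H_WH_V,\qquad H_VH_W|_\Delta\simeq H_{V\otimes W},
\end{equation}
where $\Delta\subset U^2$ is the diagonal. The fibres $H_{V,u}$ form an action of $\Rep\dG$. In particular $H_{V^*,u}$ is left and right adjoint to $H_{V,u}$.

A \emph{Hecke eigensheaf} with eigenvalue $\sigma$ is a nonzero perverse $F\in D$ with isomorphisms $\theta_V:H_VF\simeq F\boxtimes V_\sigma$ which are natural in $V$, tautological on $\Rep\Gamma$, and compatible with \eqref{fusion}.

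\subsection{}\label{decomp}
We use the decomposition theorem in the following form \cite{BBD,Mo}. Let $f$ be a representable projective map and $M$ a semisimple perverse sheaf. Then $f_*M$ is a sum of shifted simple perverse sheaves, and the class $c$ of a relatively ample line bundle induces isomorphisms $c^i:\pH^{-i}f_*M\simeq\pH^if_*M$.

In the $\ell$-adic setting $M$ should descend to a pure sheaf. This will always hold, as our sheaves are built from local systems with finite monodromy. The statement passes from varieties to our stacks and twisted sheaves. Indeed, hard Lefschetz is smooth local and implies the splitting by Deligne's criterion, and semisimplicity can be tested on an atlas with connected fibres.

\section{The determinant line bundle}\label{det}
\subsection{}
Let $\cL$ be the line bundle $y\mapsto\det R\Gamma(X,\ad y)^{-1}$ on $Y$. Its Chern class gives a natural morphism $e_B:B\to B[2]$ for $B\in D(Z)$. The line bundle $\lambda=p_1^*\cL\otimes p_0^*\cL^{-1}$ on $\Hk$ is ample relative to $(p_0,x)$. Its Chern class induces
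\begin{equation}\label{cV}
c_V(B)=H_V(e_B)-e_{H_VB}:H_VB\longrightarrow H_VB[2].
\end{equation}
Note that $\lambda$ is the relative determinant of two lattices, so it comes from the local Hecke stack.

Let $\Omega\in\dg\otimes\dg$ be the invariant tensor whose value on two weights $\mu,\nu$ of $\dG$ is
\[\kappa(\mu,\nu)=\sum_{\alpha}\langle\alpha,\mu\rangle\langle\alpha,\nu\rangle,\]
the sum being over the roots of $G$. It is nondegenerate and $\LG$-invariant, so it acts on $H_{V\otimes W}$.

Modifications at two distinct points commute, and the relative determinant of one is not affected by the other. This gives a homotopy between $c_V(H_WB)$ and $H_W(c_V(B))$ over $U^2-\Delta$.

\begin{prop}\label{comm}
For $B\in D$ we have, as classes with supports over $\Delta$,
\[c_V(H_WB)-H_W(c_V(B))=[\Delta]\,\Omega.\]
\end{prop}
\begin{proof}
Let $\cH_n\to U^n$ be the local Hecke stack with $n$ legs. The sheaf $\cS_{V_1\boxtimes\dots\boxtimes V_n}$ on it is ULA over $U^n$. For each ordering $o$ of the legs, it is the direct image of the twisted product of the $\cS_{V_i}$ from the stack $\on{Conv}_o$ of chains of modifications performed in that order. Let $\lambda_i^o$ be the line bundle on $\on{Conv}_o$ attached to the modification at $x_i$, and let $c_i^o$ be the degree two endomorphism of the direct image given by its Chern class.

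For $n=2$ the two convolution stacks, with their sheaves and line bundles, are identified off $\Delta$. Therefore
\[c_1^{12}-c_1^{21}=[\Delta]\,\omega_{V,W}\]
for a well-defined endomorphism $\omega_{V,W}$ of $\cS_{V\otimes W}$. It suffices to show that $\omega_{V,W}=\Omega$. This is \'etale local on $U$, so we may take $G$ split. Then $\omega_{V,W}\in\End_{\dG}(V\otimes W)$, naturally in $V$ and $W$.

First, $\lambda_1^o\otimes\lambda_2^o$ is the pullback of the total relative determinant on $\cH_2$, compatibly with the identification off $\Delta$. So $c_1^{12}-c_1^{21}=c_2^{21}-c_2^{12}$ as classes with supports. Thus $\omega$ is symmetric in $V$ and $W$.

Next take three legs, labelled $V,W,W'$. We have
\[c_1^{123}-c_1^{213}=[\Delta_{12}]\,\omega_{V,W},\qquad c_1^{213}-c_1^{231}=[\Delta_{13}]\,\omega_{V,W'},\]
because an endomorphism over $\Delta_{1i}$ can be computed where the remaining leg is distinct. Add these identities and restrict to $x_2=x_3$, which is transversal to both divisors. After convolving the second and third modifications, the left side becomes $c_1^{12}-c_1^{21}$ for the pair $(V,W\otimes W')$. Hence
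\[\omega_{V,W\otimes W'}=\omega_{V,W}+\omega_{V,W'}.\]
So $\omega$ is a derivation of the fibre functor in each variable. By Tannaka duality it is the action of an invariant element of $\dg\otimes\dg$.

It remains to see that $\omega$ acts by $\kappa(\mu,\nu)$ on the highest summand $V_{\mu+\nu}\subset V_\mu\otimes V_\nu$. Pull back along the section $U^2\to\cH_2$ given by the torus bundles $\mathcal O$ and $\mathcal O(\mu x_1+\nu x_2)$. Over each point of this section, the support of the twisted product in $\on{Conv}_o$ is a single point. So the pullback of $\cS_{V_\mu\boxtimes V_\nu}$ is a shifted constant sheaf, whose restriction to $\Delta$ comes from $V_{\mu+\nu}$. The scalar we want is therefore the multiplicity of $\Delta$ in $\lambda_1^{12}\otimes(\lambda_1^{21})^{-1}$. A root $\alpha$ with $a=\langle\alpha,\mu\rangle$ and $b=\langle\alpha,\nu\rangle$ contributes
\[\frac{\det R\Gamma(\mathcal O(ax_1+bx_2))\otimes\det R\Gamma(\mathcal O)}{\det R\Gamma(\mathcal O(ax_1))\otimes\det R\Gamma(\mathcal O(bx_2))}=\mathcal O(ab\,\Delta).\]
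Summing over the roots gives $\kappa(\mu,\nu)$.
\end{proof}

\begin{lemma}\label{rank}
Let $V,W$ be faithful. For any $\sigma$, the tensor
\[[\Delta]\Omega\in H^2(U^2,\End V_\sigma\boxtimes\End W_\sigma)=H^1(U,\End V_\sigma)\otimes H^1(U,\End W_\sigma)\]
has rank $h(\sigma)$.
\end{lemma}
\begin{proof}
The local system $\ad\sigma$ is a direct summand of $\End V_\sigma$ and of $\End W_\sigma$, and the tensor lies in $H^1(U,\ad\sigma)^{\otimes2}$. Identify $\ad\sigma$ with its dual by $\Omega$. Under Poincar\'e duality, contraction with the class of the diagonal is, up to sign, the natural map $H^1_c(U,\ad\sigma)\to H^1(U,\ad\sigma)$.
\end{proof}

\section{Rigid automorphic data}\label{rigiddata}
In this section the datum is rigid.

\subsection{Stabilizers}
\begin{lemma}\label{unip}
If $y$ is relevant, then $\Aut(y)^\circ$ is unipotent.
\end{lemma}
\begin{proof}
Otherwise there is a nontrivial $\mu:\mathbb G_m\to\Aut(y)$. Let $t$ be a uniformizer at $u$, and let $y_n$ be obtained by regluing $y$ at $u$ with $\mu(t^n)$. The weight $w$ summand of $\ad y$ is thereby twisted by $\pm nw\cdot u$. Since $G$ is semisimple, weights of both signs occur. So $h^0(\ad y_n)$ is unbounded, and it suffices to show that every $y_n$ is relevant.

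The cocharacter $\mu$ acts on $y_n$, and has the same centralizer in $\Aut(y_n)$ as in $\Aut(y)$. So $\chi$ is trivial on its centralizer $L$ in $\Aut(y_n)^\circ$, which is connected. Let $N^\pm\subset\Aut(y_n)^\circ$ be the attracting and repelling subgroups. Conjugation by $\mu^{\pm1}$ extends to a map $\mathbb A^1\times N^\pm\to N^\pm$ which is constant on $0\times N^\pm$. A character sheaf is invariant under conjugation, so the pullback of $\chi$ is $\Lambda\boxtimes\chi$ over $\mathbb G_m$, and hence over $\mathbb A^1$. Thus $\chi$ is trivial on $N^\pm$. It is then trivial on the dense open set $N^-LN^+$, and so on $\Aut(y_n)^\circ$.
\end{proof}

It follows that twisted sheaves on $B\!\Aut(y)$ are complexes of twisted representations of a finite group. This category is semisimple. Hence $D$ has finitely many simple perverse objects $A_1,\dots,A_r$, namely the intermediate extensions of the simple objects on relevant points. Likewise, every simple perverse object of $D(Z)$ has the form $A_i\boxtimes E$. Filtering by relevant points, we see that $\Hom^*(B,B')$ is finite-dimensional for $B,B'\in D$.

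Let $\cP$ be the category of semisimple perverse objects of $D$.

\subsection{Exactness}
\begin{prop}\label{exact}
For $A\in\cP$ we have $H_VA\simeq\bigoplus_iA_i\boxtimes E_i$, where the $E_i$ are semisimple local systems on $U$. In particular $H_{V,u}$ is t-exact and preserves $\cP$.
\end{prop}
\begin{proof}
The sheaf $p_1^*A\otimes\cS_V[1]$ is semisimple and perverse. By \S\ref{decomp} and the ULA property, the formula holds with each $E_i$ a sum of shifts of semisimple local systems. We must exclude the shifts. Let $a(V)$ be the largest $|n|$ such that $\pH^n(H_{V,u}A_i)\ne0$ for some $i$.

Choose $m$ with $e_{A_i}^m=0$ for all $i$. Since $e$ is natural, $e_B$ induces zero on the perverse cohomology of any $B$. So by \eqref{cV}, $c_V(A_i)^m$ induces zero on the perverse cohomology of $H_{V,u}A_i$. Hard Lefschetz gives $a(V)<m$ for every $V$.

Suppose $a=a(V)$ is attained at $A_i$, and put $B=H_{V,u}A_i$. Then $B$ is a sum of shifted perverse sheaves and $\pH^{-a}B\simeq\pH^aB\ne0$. Therefore
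\[\Hom^{-2a}(A_i,H_{V^*\otimes V,u}A_i)=\Hom^{-2a}(B,B)\ne0.\]
Hence $a(V^*\otimes V)\ge2a(V)$. Since $a$ is bounded, it is zero.
\end{proof}

\subsection{Construction of eigenvalues}\label{constr}
Let $\Pi$ be the pro-reductive Tannakian group, at $u$, of semisimple local systems on $U$. A semisimple $\LG$-local system is a homomorphism $\Pi\to\LG$ over $\Gamma$. By Proposition \ref{exact}, $\Pi$ acts on the functor $H_{V,u}:\cP\to\cP$ for $V\in\Rep\LG$. These actions factor through one reductive algebraic quotient of $\Pi$, because $\cP$ has finitely many simple objects and $\Rep\LG$ has a tensor generator.

A \emph{Hecke object} is an $F\in\on{Ind}\cP$ with natural, tensor compatible isomorphisms $\theta_V:H_{V,u}F\simeq F\otimes V$ for $V\in\Rep\dG$. We call it an \emph{ind-eigensheaf} with eigenvalue $\sigma$ if $\theta_V$ is $\Pi$-equivariant for $V\in\Rep\LG$, where $\Pi$ acts on $V$ through $\sigma$. A morphism of local systems is determined by one fibre. So for nonzero $F\in\cP$ this is the same as a Hecke eigensheaf.

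\begin{prop}\label{eigen}
Let $A\in\cP$ be simple. There are a semisimple $\sigma=\sigma_A$ and an ind-eigensheaf $F_A$ with eigenvalue $\sigma$, carrying an action of $\dG_\sigma$, with the following properties.
\begin{enumerate}
\item $(F_A\otimes V)^{\dG_\sigma}\simeq H_{V,u}A$ for $V\in\Rep\dG$. In particular $A$ is the summand of invariants in $F_A$, and $F_A\in\cP$ if $\dG_\sigma$ is finite.
\item Let $F'$ be an ind-eigensheaf with eigenvalue $\sigma'$. If $\Hom(A,F')\ne0$, then $\sigma'$ is $\dG$-conjugate to $\sigma$. If $\sigma'=\sigma$, every map $A\to F'$ extends uniquely to a map of Hecke objects $F_A\to F'$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $F_0=H_{\mathcal O(\dG),u}A$ be the free Hecke object on $A$. It has an action of $\dG$ with $(F_0\otimes V)^{\dG}=H_{V,u}A$. Through $\theta_V$, an element $\gamma\in\Pi$ acts on $F_0\otimes V$ by a matrix $g_V(\gamma)$ with entries in $\End F_0$.

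Consider the action of $\Pi\times\Pi$ on $H_{V,u}H_{W,u}F_0=F_0\otimes V\otimes W$. Computing the action of $(\gamma,1)$ in the two orders of \eqref{fusion} gives $H_{W,u}(g_V(\gamma))=g_V(\gamma)\otimes1$. So the entries are endomorphisms of the Hecke object $F_0$. By naturality of the $\Pi$-action, such endomorphisms commute with every $g_W(\gamma')$. The entries therefore generate a commutative algebra $R$. By \eqref{fusion}, $g$ is an $R$-valued homomorphism to $\LG$ from the algebraic quotient of $\Pi$ above. In particular $R$ is finitely generated.

The scheme of homomorphisms from a reductive group to $\LG$ is a disjoint union of open, reduced $\dG$-orbits \cite{Br}. It contains $\on{Spec}R$ as a closed $\dG$-stable subscheme. By freeness, $R^{\dG}\subset\End A=\Lambda$. Hence $\on{Spec}R$ is one orbit $\dG/\dG_\sigma$. Let $F_A$ be the fibre at $\sigma$ of the equivariant $R$-module $F_0$. Then (1) is Frobenius reciprocity.

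For (2), a map $A\to F'$ extends uniquely to a map of Hecke objects $F_0\to F'$. This map intertwines $g$ with $\sigma'$. If it is nonzero, then $\sigma'$ is a point of $\on{Spec}R$ and the map factors through the fibre there.
\end{proof}

\section{Main results}\label{main}
The first theorem concerns all automorphic data.

\begin{theorem}\label{ext}
Let $F$ be a Hecke eigensheaf with eigenvalue $\sigma$, for an arbitrary automorphic datum. Then for every $n\geq0$,
\[\dim\Ext^n(F,F)\ge\binom{h(\sigma)}{n}.\]
\end{theorem}

\begin{theorem}\label{rigid}
Assume that the automorphic datum is rigid.
\begin{enumerate}
\item Every simple perverse $A\in D$ is a direct summand of a semisimple Hecke eigensheaf with eigenvalue $\sigma_A$.
\item The eigenvalue of any Hecke eigensheaf is isomorphic to one of the finitely many $\sigma_A$.
\item Each $\sigma_A$ is irreducible, and $H^*(X,j_{!*}\ad\sigma_A)=0$.
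\end{enumerate}
\end{theorem}

\begin{corollary}\label{forms}
Let $G$ be split, and let the rigid datum be defined over $\mathbb F_q$. Let $f\neq0$ be an automorphic form, unramified on $U$, on which each $K_x(\mathbb F_q)$ acts by the character of $\chi_x$. If $f$ is a Hecke eigenform, then its Satake parameters are the Frobenius classes of a Weil $\dG$-local system on $U$ which is geometrically irreducible and cohomologically rigid.
\end{corollary}

\section{Proofs}\label{proofs}
Throughout, $V\in\Rep\LG$ is a fixed faithful representation.

\subsection{Proof of Theorem \ref{ext}}
Let $W$ be faithful as well. Through $\theta_W$, the functor $H_W$ gives a ring homomorphism
\[H_W:\Ext^*(F,F)\to\Ext^*(F,F)\otimes H^*(U,\End W_\sigma).\]
Since $c_V(F\boxtimes W_\sigma)=c_V(F)\boxtimes\id$, Proposition \ref{comm} reads
\[H_W(c_V(F))=c_V(F)\boxtimes\id-\id_F\otimes[\Delta]\Omega.\]
Take the component in $H^1(U,\End V_\sigma)$ along the first leg, and contract it with linear forms. By Lemma \ref{rank} we obtain $\xi_1,\dots,\xi_h\in\Ext^1(F,F)$, where $h=h(\sigma)$, such that
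\[H_W(\xi_i)=\xi_i\otimes1+1\otimes v_i\]
with $v_1,\dots,v_h\in H^1(U,\End W_\sigma)$ linearly independent.

For $I\subset\{1,\dots,h\}$ let $\xi_I$ be the ordered product. As $H^2(U,-)=0$,
\[H_W(\xi_I)=\xi_I\otimes1+\sum_{i\in I}\pm\,\xi_{I-i}\otimes v_i.\]
A relation $\sum_{|I|=n}a_I\xi_I=0$ thus gives $\sum_{I\ni i}\pm a_I\xi_{I-i}=0$ for each $i$. By induction on $n$, starting from $\id_F\ne0$, the $\xi_I$ are linearly independent.\qed

\subsection{Irreducibility}\label{irred}
From now on the datum is rigid. Let $F\ne0$ be an ind-eigensheaf with eigenvalue $\sigma$. We show that $\dG_\sigma$ is finite.

\subsubsection{}\label{heights}
A \emph{Lefschetz pair} consists of an object
\[B\simeq\bigoplus_iA_i\boxtimes(j_{!*}E_i\oplus J_i)\in D(X),\]
with $E_i$ semisimple local systems and $J_i$ complexes supported on $S$, and a morphism $c:B\to B[2]$ inducing an isomorphism $\pH^0B\simeq\pH^2B$. The first summands lie in perverse degree $1$, so this is a condition over $S$.

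Let $\pi:Y\times X\to Y$ be the projection. For $m=0,2$ define objects of $\cP$ by
\[h^m=\pH^m(\pi_*B),\qquad J^m=\pi_*(\pH^mB),\qquad N(B)=\bigoplus_iA_i\otimes E_{i,u}^\Pi.\]
Both $H^0(U,E_i)$ and $H^2_c(U,E_i)$ equal $E_{i,u}^\Pi$. So restriction to $U$ and extension by zero give exact sequences
\[0\to J^0\to h^0\to N(B)\to0,\qquad0\to N(B)\to h^2\to J^2\to0.\]
The map $c:h^0\to h^2$ induces an isomorphism $J^0\to J^2$. Hence the kernel of $h^0\to J^2$ projects isomorphically to $N(B)$, and $c$ carries this kernel into $N(B)\subset h^2$. This defines the \emph{height}
\[\eta(B,c)\in\End N(B).\]
It has three properties, each immediate from the definition.
\begin{itemize}
\item[(a)] It is natural for morphisms of pairs commuting with $c$.
\item[(b)] It commutes with $H_{W,u}$, by Proposition \ref{exact}.
\item[(c)] For $\varphi\in\End(B|_{Y\times u})$, the pair $(B,c+[u]\varphi)$ is Lefschetz, with height $\eta(B,c)+\varphi^\Pi$. Here $\varphi^\Pi$ is the component of $\varphi$ on the summand $N(B)$ of $B|_{Y\times u}$.
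\end{itemize}
For (c), note that $[u]\varphi$ kills $J^0$ and takes values in $N(B)\subset h^2$.

\subsubsection{}
We now extend the Hecke functor over $S$. For a large integer $m$, let $Q\to Y\times X$ classify triples $(y,x,\mathcal V)$, where $\mathcal V$ is a vector bundle with
\[\ad y(-mx)\subset\mathcal V\subset\ad y(mx).\]
It is projective over $Y\times X$. The Pl\"ucker bundle
\[\lambda_Q=\det R\Gamma(\mathcal V)^{-1}\otimes\det R\Gamma(\ad y)\]
is relatively ample. The rule $(y_0,y_1,x)\mapsto(y_0,x,\ad y_1)$ defines a finite map $\nu$ from the support of $\cS_V$ to $Q|_U$, and $\nu^*\lambda_Q=\lambda$.

For $A\in\cP$, the sheaf
\[M(A)=\nu_*(p_1^*A\otimes\cS_V)\otimes V_\sigma^*\]
is semisimple and perverse up to the shift $[1]$. Let $\bar M(A)$ be its intermediate extension to $Q$. Let $\bar H(A)\in D(X)$ be the direct image of $\bar M(A)$, and let $\bar c(A)$ be induced by $c_1(\lambda_Q)$. Over $U$ these are $H_V(A)\otimes V_\sigma^*$ and $c_V(A)$.

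By \S\ref{decomp}, $(\bar H(A),\bar c(A))$ is a Lefschetz pair, functorial in $A$. We obtain a functor $N(A)=N(\bar H(A))$ from $\cP$ to itself, and a natural endomorphism $\eta(A)$ of it.

\begin{lemma}\label{heightcomm}
For $W\in\Rep\LG$ we have, under the fusion isomorphism $N(H_{W,u}A)\simeq H_{W,u}N(A)$,
\[\eta(H_{W,u}A)-H_{W,u}(\eta(A))=\Omega^\Pi.\]
\end{lemma}
\begin{proof}
Put $X'=X-u$. Let $Q'$ classify a modification $y_0\dashrightarrow y_1$ at $u$ in the support of $\cS_W$, together with a point $(y_1,x,\mathcal V)$ of $Q|_{X'}$. As $x\ne u$, a lattice at $x$ for $\ad y_1$ is the same as a lattice at $x$ for $\ad y_0$. This gives two projections $q_0,q_1:Q'\to Q|_{X'}$, with $q_0^*\lambda_Q=q_1^*\lambda_Q$. Consider the shifted semisimple perverse sheaf
\[M'=q_1^*\bar M(A)\otimes\cS_W.\]
We compute its direct image along $(y_0,x):Q'\to Y\times X'$ in two ways.

By proper base change it is $H_{W,u}\bar H(A)|_{X'}$, and the line bundle induces $H_{W,u}(\bar c(A))$. On the other hand, $q_{0*}M'$ is a semisimple complex by \S\ref{decomp}. Over $U-u$ it equals $M(H_{W,u}A)$, by commuting the two modifications. Hence it is the sum of $\bar M(H_{W,u}A)$ and a complex supported over $S$. The class $c_1(\lambda_Q)$ respects this decomposition. We get an isomorphism
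\begin{equation}\label{glue}
H_{W,u}\bar H(A)\simeq\bar H(H_{W,u}A)\oplus J
\end{equation}
over $X'$, with $J$ supported on $Y\times S$, together with a homotopy between $H_{W,u}(\bar c(A))$ and an operator $\bar c(H_{W,u}A)\oplus c_J$.

Over $U-u$, this isomorphism and this homotopy are those given by commuting the modifications. So \eqref{glue} glues with the fusion isomorphism over $U$ to an isomorphism over $X$. The difference of the two operators is then a class with supports at $u$, which by excision can be computed over $U$. Proposition \ref{comm}, restricted to $U\times u$, gives
\[\bar c(H_{W,u}A)\oplus c_J=H_{W,u}(\bar c(A))+[u]\Omega.\]
By (b) and (c), the right side defines a Lefschetz pair of height $H_{W,u}(\eta(A))+\Omega^\Pi$. The inclusion of the first summand of \eqref{glue} is an isomorphism on $N$. So by (a) this height is $\eta(H_{W,u}A)$.
\end{proof}

\subsubsection{}
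Since $\cP$ has finitely many simple objects, there is one monic polynomial $P$ which annihilates $\eta(A)$ for all $A\in\cP$. The same holds on $\on{Ind}\cP$, and Lemma \ref{heightcomm} extends there by naturality.

We apply this to $F$. We have $N(F)=F\otimes C$, where $C=\End(V)^\Pi$. Let $\mathfrak s=\dg^\Pi=\on{Lie}\dG_\sigma$. Write the component of $\Omega$ in $\mathfrak s\otimes\mathfrak s$ as $\sum z_a\otimes z^a$, where $(z_a)$ and $(z^a)$ are bases of $\mathfrak s$. Use $\theta_W$ to identify $N(H_{W,u}F)$ with $F\otimes C\otimes W$. Then $\eta(H_{W,u}F)=\eta(F)\otimes1$ by naturality. Also $\Omega^\Pi=\sum z_a\otimes z^a$, with $z_a$ acting on $C$ by left multiplication and $z^a$ acting on $W$. As $P$ annihilates $H_{W,u}(\eta(F))$, the lemma gives
\[P\Big(\eta(F)\otimes1-\sum_az_a\otimes z^a\Big)=0\quad\text{on }F\otimes C\otimes W.\]

This holds for every $W$, and the enveloping algebra $U(\dg)$ acts faithfully on the sum of all $W$. So the identity holds in $\End(F\otimes C)\otimes U(\dg)$. Its top symbol is
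\[\Big(\sum_az_a\otimes z^a\Big)^{\deg P}=0\quad\text{in }\End(C)\otimes\on{Sym}\dg.\]
Applying this to $\id_V\in C$, we see that every element of $\mathfrak s$ is nilpotent on $V$. But $\dG_\sigma$ is reductive, being the centralizer of a reductive group, and $V$ is faithful. Hence $\dG_\sigma$ is finite.

\subsection{Proof of Theorem \ref{rigid}}
By \S\ref{irred}, each $\sigma_A$ is irreducible. So $F_A\in\cP$ by Proposition \ref{eigen}(1), which proves (1).

For (2), let $F$ be any Hecke eigensheaf, with eigenvalue $\sigma$. The functor $H_{V,u}$ and its adjoint are exact and preserve $\cP$. Hence
\[H_{V,u}(\soc F)=\soc(H_{V,u}F)=\soc F\otimes V_{\sigma,u}.\]
The semisimple subobject $H_V(\soc F)$ of $F\boxtimes V_\sigma$ lies in $\soc F\boxtimes\soc V_\sigma$. Comparing fibres, we find that $V_\sigma$ is semisimple and $H_V(\soc F)=\soc F\boxtimes V_\sigma$. This argument applies to every representation, so $\soc F$ is an eigensheaf with eigenvalue $\sigma$. Now Proposition \ref{eigen}(2) gives (2).

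For (3), put $\sigma=\sigma_A$ and $F=F_A$. We have $H^0(X,j_{!*}\ad\sigma)=\mathfrak s=0$, and $H^2$ vanishes by duality. It remains to prove that $h(\sigma)=0$.

\subsubsection{}
Take $W=V$, and put $H=H_VH_W$ and $\cE=V_\sigma\boxtimes W_\sigma$. Substituting \eqref{cV} in Proposition \ref{comm} gives
\[H(e_F)=H_V(e_{H_WF})+H_W(e_{H_VF})-e_{HF}-[\Delta]\Omega\]
on $HF=F\boxtimes\cE$. The first term on the right is $H_V(e_F)\boxtimes\id$. Its component of $Y$-degree $0$ comes from $H^2(U,\End V_\sigma)=0$. The same holds for the second term, and the third has $Y$-degree $2$. Thus
\begin{equation}\label{zero}
H(e_F)=-\id_F\otimes[\Delta]\Omega+(\text{terms of positive $Y$-degree}).
\end{equation}

\subsubsection{}
Choose a relevant point $y$ with $i_y^!F\ne0$, minimal for the closure order. Choose a simple object $L$ on $y$ with $\Hom^*(L,i_y^!F)\ne0$, and let $A'$ be its intermediate extension. The cone of $i_{y!}L\to A'$ is filtered by extensions by zero from smaller relevant points, where the costalks of $F$ vanish. So
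\[\Ext^*(A',F)=\Hom^*(i_{y!}L,F)\ne0.\]
By Lemma \ref{unip}, $\Hom^2(i_{y!}L,i_{y!}L)=\Hom^2(L,L)=0$. Therefore $e$ acts by zero on $\Ext^*(A',F)$. Let $f\in\Ext^n(A',F)$ be nonzero with $n$ minimal. Then
\begin{equation}\label{vanish}
H(e_F)\circ H(f)=0.
\end{equation}

\subsubsection{}
By Proposition \ref{exact}, $HA'=\bigoplus A_i\boxtimes E_i$ with $E_i$ semisimple local systems on $U^2$. Put $z=(u,u)$. Adjunction and the eigensheaf property give
\begin{equation}\label{adj}
\Hom^m(H_zA',F)=\Ext^m(A',F)\otimes\cE_z^*.
\end{equation}
Hence $\Ext^m(A_i,F)=0$ for $m<n$ whenever $E_i\ne0$. By \eqref{kunneth}, $H(f)$ is then purely of $Y$-degree $n$. In other words it is a map of local systems
\[\phi:\cE'=\bigoplus_i\Ext^n(A_i,F)^*\otimes E_i\longrightarrow\cE.\]
For $0\ne\beta\in\cE_z^*$, the composite $(\id\otimes\beta)\circ H_z(f)$ corresponds under \eqref{adj} to $f\otimes\beta\ne0$. So $\phi$ is surjective. As $\cE'$ is semisimple, $\phi$ has a section.

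By \eqref{zero}, the component of \eqref{vanish} of $Y$-degree $n$ says that $([\Delta]\Omega)\circ\phi=0$. Composing with the section gives $[\Delta]\Omega=0$ in $H^2(U^2,\End\cE)$. By Lemma \ref{rank}, $h(\sigma)=0$.\qed

\subsection{Proof of Corollary \ref{forms}}
Forms of the given type are supported on relevant points. On the rational forms of one such point, they are spanned by the trace functions of the Frobenius stable simple objects, by orthogonality of characters. By triangularity, the whole space is spanned by the trace functions of the Frobenius stable $A_i$.

Fix such an $A$ with a Weil structure, and let $\sigma=\sigma_A$. Proposition \ref{eigen}(2) shows that $\on{Fr}^*\sigma\simeq\sigma$. It also shows that each such isomorphism $\varphi$ extends the Weil structure from $A$ to $F_A$, making $F_A$ an eigensheaf for the Weil local system $(\sigma,\varphi)$. The trace function $f_\varphi$ is then zero or an eigenform with the Satake parameters of $(\sigma,\varphi)$.

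These Weil structures differ by the action of the finite group $\dG_\sigma$, and $A$ is the summand of invariants. So the trace function of $A$ is the average of the $f_\varphi$. Thus the $f_\varphi$ span the space, and every system of eigenvalues in it is that of some $(\sigma_A,\varphi)$. Now apply Theorem \ref{rigid}(3).\qed

\section{Examples}\label{examples}
\subsection{Conductors}\label{cond}
For $x\in S$ let $a_x=\on{Sw}_x(\ad\sigma)+\dim\dg-\dim\dg^{I_x}$ be the adjoint Artin conductor. For connections, replace the Swan conductor by the irregularity and $I_x$ by the local differential Galois group. By Theorem \ref{rigid} and the Euler--Poincar\'e formula, every eigenvalue of a rigid datum on a curve of genus $g$ satisfies
\begin{equation}\label{sum}
\sum_{x\in S}a_x=(2-2g)\dim\dg.
\end{equation}
Let $G$ be split, and let $d(K_x)$ be the codimension of $K_x$ relative to $G(\mathcal O_x)$. Then $\dim Y=(g-1)\dim\dg+\sum d(K_x)$. When $\dim Y=0$, equation \eqref{sum} is therefore the sum of the identities $a_x=2d(K_x)$ conjectured in \cite{Y1}.

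\subsection{Euphotic data}
Let $G$ be split and take a euphotic datum on $\mathbb P^1-\{0,\infty\}$ in the sense of \cite{JY}. Its level at $0$ is a parahoric subgroup, with Levi quotient $L_0$ say. Jakob and Yun show that there are finitely many simple automorphic sheaves, so the datum is rigid. They attach to it finitely many semisimple $\dG$-local systems $\tau$ \cite[\S1.4]{JY}.

By their formula for the Hecke functors, each constituent of $\ad\tau$ occurs in $H_{\dg}A$ for some simple $A$. This object is a summand of $F_A\boxtimes\ad\sigma_A$. Hence \emph{all euphotic local systems are irreducible and cohomologically rigid}, which settles the rigidity problem of \cite[\S1.6]{JY}.

They also show that the monodromy at $0$ is the unipotent class attached to the two-sided cell of the longest element of the Weyl group of $L_0$. Its centralizer has dimension $\dim L_0$ by \cite{Lu}. So \eqref{sum} gives
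\[\on{Sw}_\infty(\ad\tau)-\dim\dg^{I_\infty}=\dim L_0.\]

\subsection{Epipelagic data and $\theta$-connections}
The datum attached in \cite{Y2} to a stable functional is rigid. So its eigenvalues are irreducible and cohomologically rigid, for inner and outer gradings and all Kac coordinates. In the de Rham setting, whenever the eigenvalue is identified with a $\theta$-connection as in \cite{Z,CY}, this recovers the vanishing theorems of \cite{FG,C} without using the connection matrix.

\subsection{Airy data}
For the rigid data of \cite{JKY}, with $G$ semisimple, we have $U=\mathbb A^1$. Theorem \ref{rigid} shows that their Airy sheaves are irreducible and cohomologically rigid. As there is only one singular point, \eqref{sum} determines the conductor: $a_\infty=2\dim\dg$.

\begin{thebibliography}{BZSV}
\bibitem[B]{B} A. Beilinson, \emph{Height pairing between algebraic cycles}, in Lecture Notes in Math. 1289, Springer, 1987.
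\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BF]{BF} R. Bezrukavnikov, M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[Br]{Br} M. Brion, \emph{Homomorphisms of algebraic groups: representability and rigidity}, Michigan Math. J. 72 (2022).
\bibitem[C]{C} T.-H. Chen, \emph{Vinberg's $\theta$-groups and rigid connections}, arXiv:1409.3517.
\bibitem[CY]{CY} T.-H. Chen, L. Yi, \emph{Geometric Langlands for irregular theta connections and epipelagic representations}, arXiv:2407.20593.
\bibitem[FG]{FG} E. Frenkel, B. Gross, \emph{A rigid irregular connection on the projective line}, Ann. of Math. 170 (2009).
\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.
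\bibitem[HNY]{HNY} J. Heinloth, B. C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).
\bibitem[JKY]{JKY} K. Jakob, M. Kamgarpour, L. Yi, \emph{Airy sheaves for reductive groups}, arXiv:2111.02256.
\bibitem[JY]{JY} K. Jakob, Z. Yun, \emph{Euphotic representations and rigid automorphic data}, arXiv:2008.04029.
\bibitem[LZ]{LZ} V. Lafforgue, X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem[LW]{LW} S. Liu, Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).
\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[Mo]{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
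\bibitem[W]{W} Z. Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.
\bibitem[XY]{XY} D. Xu, L. Yi, \emph{Frobenius structure on rigid connections and arithmetic applications}, arXiv:2603.09252.
\bibitem[Y1]{Y1} Z. Yun, \emph{Rigidity in automorphic representations and local systems}, Current Developments in Mathematics 2013; arXiv:1405.3035.
\bibitem[Y2]{Y2} Z. Yun, \emph{Epipelagic representations and rigid local systems}, Selecta Math. 22 (2016).
\bibitem[Z]{Z} X. Zhu, \emph{Frenkel--Gross' irregular connection and Heinloth--Ng\^o--Yun's are the same}, arXiv:1603.05796.
\end{thebibliography}
\end{document}
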